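\documentclass[a4paper,11pt]{article}
\usepackage{a4wide, amsmath, amssymb, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bi}{\mathbf{i}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
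\newtheorem{mydef}[lemma]{Definition}
\newtheorem*{conj}{Conjecture}

\title{\sffamily\bfseries On the unramified Fontaine--Mazur conjecture\\ for quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $2$-class tower group of $100\%$ of quadratic fields has no non-trivial uniform quotient. This is the uniform version of the unramified Fontaine--Mazur conjecture at $p = 2$ for these fields. More generally, for each $n$ and for $100\%$ of quadratic fields, an unramified representation into $\GL_n(\Z_2)$ that is trivial modulo $4$ is trivial. The proof combines a reciprocity law and an equidistribution theorem for Milnor invariants of primes with a first moment computation along the lower central series of a $2$-adic analytic group.
\end{abstract}

\section{Introduction}
In 1964 Golod and Shafarevich \cite{GS} showed that the maximal unramified pro-$p$ extension of a number field can be infinite. Their argument compares the numbers of generators and relations, and it leaves the structure of the resulting Galois groups largely open. Fontaine and Mazur \cite[Conjecture 5b]{FM} predicted that these groups never have an infinite $p$-adic analytic quotient.

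A pro-$p$ group $U$ is called \emph{uniform} if it is finitely generated and torsion-free, and $[U, U] \subseteq U^p$ (respectively $[U, U] \subseteq U^4$ if $p = 2$). Every compact $p$-adic analytic group has an open uniform subgroup \cite{DDMS}. Hence the prediction of Fontaine and Mazur, taken over all number fields, is equivalent to the following statement.

\begin{conj}[Uniform version]
Let $K$ be a number field. The Galois group of the maximal unramified pro-$p$ extension of $K$ has no non-trivial uniform quotient.
\end{conj}

The first cases are due to Boston \cite{Boston1, Boston2}, whose method was extended by Wingberg \cite{Wingberg} and Hajir--Maire \cite{HM}. It exploits a field automorphism of order prime to $p$, and therefore does not apply to quadratic fields at $p = 2$. For the tamely ramified analogue, Labute \cite{Labute} found criteria in terms of linking numbers, which were recently refined by Feuerpfeil \cite{Feuerpfeil}. Further cases of the Fontaine--Mazur conjecture in dimensions two and three are treated in \cite{Luo, Ohkubo}.

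In this paper $K$ is a quadratic field and $p = 2$. We write $G_K$ for the Galois group of the maximal pro-$2$ extension of $K$ unramified at all finite places. By genus theory and \cite{GS}, this group is infinite for almost all $K$. Maire \cite{Maire} proved that the conjecture holds for more than $99\%$ of the imaginary quadratic fields, by relating it to the $4$-rank of the class group. Indeed, a non-trivial uniform quotient has dimension at least $3$ and at most the $4$-rank, and the distribution of the $4$-rank was found by Fouvry and Kl\"uners \cite{FK}. However, every value of the $4$-rank occurs with positive density, so this argument cannot reach density one. Our main result does.

\begin{theorem}
\label{tUniform}
For $100\%$ of the quadratic fields $K$, ordered by the absolute value of the discriminant, $G_K$ has no non-trivial uniform quotient.
\end{theorem}

The theorem applies to real and imaginary fields alike, and it excludes quotients of all dimensions at once. By \cite[Theorem 4.20]{DDMS} it follows that every powerful quotient of $G_K$ is finite for these fields. We deduce Theorem \ref{tUniform} from a statement about representations whose image need not be uniform.

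\begin{theorem}
\label{tRep}
Let $n \geq 1$. For $100\%$ of the quadratic fields $K$, every continuous homomorphism $\rho: G_K \rightarrow \GL_n(\Z_2)$ that is trivial modulo $4$ is trivial.
\end{theorem}

Both theorems are unconditional. We stress that for an individual field the uniform version is weaker than the absence of infinite analytic quotients. We prove nothing about representations that are non-trivial modulo $4$, nor about odd $p$.

Let us describe the proof. The Galois group of the tower over $\Q$ is generated by involutions $x_1, \dots, x_t$, one for each ramified prime. Each $x_i$ commutes with a Frobenius element, which is a word $y_i$ in the generators. A representation thus gives a solution of $t$ equations in a $2$-adic analytic group $\Delta$. We count the solutions modulo the $k$-th term of the lower central series of $\Delta$. At each step there are as many unknowns as equations, so for random words the expected number of solutions would stay bounded. On the other hand, a single solution has about $2^{k \dim \Delta}$ conjugates if $\Delta$ is semisimple. There are three obstacles to turning this into a proof.

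First, we have no control over those coefficients of $y_i$ in which a prime is repeated. We only use the coefficients indexed by distinct primes, which are the arithmetic Milnor invariants of Morishita \cite{Morishita}. Following Smith \cite{Smith0, Smith}, we let $k + 1$ prime factors vary over a product set and compare the vertices of cubes. This leads to the equidistribution result in Theorem \ref{tEqui}.

Second, the words $y_i$ are not independent, since they obey a reciprocity law. This law, Theorem \ref{tRec}, is an arithmetic form of Milnor's cyclic symmetry \cite{Milnor} and extends R\'edei reciprocity. Koymans and Pagano \cite[Theorem 3.2]{KP} derived a reciprocity law of arbitrary depth from Hilbert reciprocity, and we use the same principle to obtain a version for arbitrary Lie monomials. Because of reciprocity, some linear combinations of the obstructions to lifting a solution need not oscillate. Proposition \ref{pDegenerate} shows that these form a space of dimension at most $m$, where $m$ is the dimension of the $(-1)$-eigenspace of an involution on the Lie algebra of $\Delta$. The average number of solutions then grows by a factor of at most $2^m$ at each step, and this suffices because $m < \dim \Delta$.

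Finally, the group $\Delta$ varies with $K$. We reduce to finitely many semisimple groups by a compactness argument, which uses Smith's theorem on $2$-class groups \cite{Smith}.

\subsection{Notation and conventions}
\begin{itemize}
\item We write $[t] = \{1, \dots, t\}$, and $\EE$ for the average over a finite set.
\item Homomorphisms are continuous and subgroups are closed. An involution is an element of order exactly $2$. Group commutators are $[a, b] = a^{-1}b^{-1}ab$, and $H = H_1 \supseteq H_2 \supseteq \dots$ is the lower central series of a pro-$2$ group $H$.
\item The letter $D$ denotes the discriminant of a quadratic field $K$, and $q_1 < \dots < q_t$ are its prime divisors. We write $D = q_1^\ast \cdots q_t^\ast$ for the factorization into prime discriminants. Densities are taken with respect to $|D|$.
\item The character $\chi_d$ of $\Q(\sqrt{d})$ takes values in $\FF_2$, and $\Cl(K)$ is the narrow class group.
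\item The R\'edei matrix $R = R(D)$ is the $t \times t$ matrix over $\FF_2$ with row sums zero and $(q_j^\ast/q_i) = (-1)^{R_{ij}}$ for $i \neq j$. By R\'edei's theorem, $\dim \ker R - 1$ is the $4$-rank of $\Cl(K)$.
\end{itemize}

\section{Preliminaries}
\subsection{Generators and relations}
Let $\GG$ be the maximal pro-$2$ quotient of $G_\Q$, and fix a decomposition group at every place. For an odd prime $q$, the maximal pro-$2$ quotient of $G_{\Q_q}$ is generated by a generator $\sigma_q$ of inertia and a Frobenius $\varphi_q$, with the single relation $\varphi_q \sigma_q \varphi_q^{-1} = \sigma_q^q$. At $2$ we choose a Frobenius $\varphi_2$ and inertia elements $\sigma_2, \sigma_2'$ dual to $\chi_2, \chi_{-1}$. These two elements generate inertia as a normal subgroup of the decomposition group.

The $\sigma_q$ together with $\sigma_2'$ are dual to a basis of $\Hom(\GG, \FF_2)$, so they generate $\GG$. Let $F \rightarrow \GG$ be the corresponding surjection from the free pro-$2$ group on symbols with the same names. A homomorphism from $F$ to a finite $2$-group is an assignment of the generators that kills all but finitely many of them. We fix, for the whole paper, lifts $y_q \in F$ of the $\varphi_q$ and a lift $y_\infty \in F$ of complex conjugation. For odd $q$ put $r_q = y_q \sigma_q y_q^{-1} \sigma_q^{-q}$. The next lemma is a form of Koch's presentation \cite[Chapter 11]{Koch}.

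\begin{lemma}
\label{lKoch}
Let $H$ be a finite $2$-group and let $\psi: F \rightarrow H$ kill $\sigma_2$ and $\sigma_2'$.
\begin{enumerate}
\item[(a)] If $\psi(r_q) = 1$ for all odd $q$, then $\psi$ factors through $\GG$.
\item[(b)] If all $\psi(r_q)$ lie in a central subgroup $Z$ of exponent $2$, then $\psi(y_\infty)^2 \prod_q \psi(r_q) = 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be central of exponent $2$, and suppose that $\psi \bmod Z$ factors through $\GG$. The obstruction to lifting $G_\Q \rightarrow H/Z$ to $H$ lies in $H^2(G_\Q, Z) = \mathrm{Br}(\Q)[2] \otimes Z$. Its local invariant is $\psi(r_q)$ at an odd prime $q$ and $\psi(y_\infty)^2$ at infinity. It is trivial at $2$, where the map is unramified. So the formula in $(b)$ is Hilbert reciprocity.

If all $\psi(r_q)$ are trivial, then all local invariants vanish and a lift $\GG \rightarrow H$ exists. It differs from $\psi$ on finitely many generators, by elements of $Z$. After twisting by a character $\GG \rightarrow Z$, it agrees with $\psi$. This proves $(a)$ by induction on $|H|$. Applying $(a)$ to $H/Z$ justifies our assumption in the situation of $(b)$.
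\end{proof}

Given $D$ and a tuple $g = (g_1, \dots, g_t)$ of involutions in a pro-$2$ group, let $\ev_{D, g}$ be the following homomorphism on $F$. A generator $\sigma$ that belongs to the prime $q_i$ and satisfies $\chi_D(\sigma) = 1$ is sent to $g_i$, and all other generators are sent to $1$. Put
\[
y_i(g) = \ev_{D, g}(y_{q_i}), \qquad c_i(g) = [g_i, y_i(g)].
\]
For $j \neq i$, the exponent sum of $g_j$ in $y_i(g)$ is $\chi_{q_j^\ast}(\varphi_{q_i}) = R_{ij}$ modulo $2$.

Let $\widetilde{G}_K$ be the Galois group over $\Q$ of the extension that defines $G_K$. Its inertia group at $q_i$ is generated by an involution $x_i \notin G_K$, and the projection $F \rightarrow \widetilde{G}_K$ equals $\ev_{D, x}$. Since Frobenius normalizes inertia, we have
\begin{equation}
\label{eTower}
\widetilde{G}_K = \langle x_1, \dots, x_t \rangle, \qquad c_i(x) = 1 \text{ for all } i \in [t].
\end{equation}

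\subsection{Milnor invariants}
Let $p_1, \dots, p_a$ be distinct odd primes and let $y \in F$. Map $F$ to the non-commutative power series over $\FF_2$ by sending $\sigma_{p_j}$ to $1 + u_j$ and the other generators to $1$. We write $\mu(p_1, \dots, p_a; y)$ for the coefficient of $u_1 \cdots u_a$ in the image of $y$.

For a finite set $I$, let $\Lie(I) \subseteq \FF_2\langle u_i : i \in I \rangle$ be the span of the Lie monomials that contain each $u_i$ exactly once. This is the multilinear part of the free Lie algebra, so its elements can be evaluated in any Lie algebra over $\FF_2$.

\begin{lemma}
\label{lSplit}
Let $Q = (p_1, \dots, p_k)$ consist of $k \geq 2$ distinct odd primes. For $I \subseteq [k]$, let $e_I$ be the endomorphism of $F$ that kills $\sigma_{p_j}$ for $j \in I$ and fixes the other generators. Every $y \in F$ can be written as $y = \beta w$, where
\begin{itemize}
\item $w$ is a word, depending only on $k$, in the elements $e_I(y)$ with $I \neq \varnothing$;
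\item $\beta \in F_k$ is congruent modulo $F_{k + 1}$ to a product of $\Z_2$-powers of iterated commutators of length $k$ containing each $\sigma_{p_j}$ once.
\end{itemize}
Let $m(Q; y) \in \Lie([k])$ be the Lie element defined by $\beta$. Its coefficient at $u_{j_1} \cdots u_{j_k}$ is $\mu(p_{j_1}, \dots, p_{j_k}; y)$ plus a universal polynomial in the invariants $\mu(p_{i_1}, \dots, p_{i_a}; y)$ with $a < k$.
\end{lemma}

\begin{proof}
Put $\beta_0 = y$, $\beta_j = \beta_{j - 1} e_{\{j\}}(\beta_{j - 1})^{-1}$ and $\beta = \beta_k$. Then $\beta^{-1}y$ has the required shape. The $e_{\{j\}}$ are commuting idempotents, so each of them kills $\beta$. Hence every non-constant monomial in the Magnus expansion of $\beta$ over $\Z_2$ involves all of $p_1, \dots, p_k$. The Magnus--Witt description of the lower central series gives the second point. The last claim follows by comparing multilinear coefficients in $y = \beta w$, since no $e_I(y)$ with $I \neq \varnothing$ has a monomial involving all $k$ primes.
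\end{proof}

Fix $k \geq 2$ and put $\Lie_i = \Lie(\{0, \dots, k\} - \{i\})$. By a \emph{tree} we mean a tree with trivalent inner vertices and leaves labelled $0, \dots, k$. Rooting a tree $\TT$ at the leaf $i$ gives a monomial $\TT_i \in \Lie_i$. The following is well known in link theory, see \cite{HabMas}.

\begin{lemma}
\label{lTree}
For every $M_0 \in \Lie_0$ there are unique $M_i \in \Lie_i$, $i \in [k]$, with $\sum_{i = 0}^k [u_i, M_i] = 0$. If $M_0 = \TT_0$, then $M_i = \TT_i$.
\end{lemma}

\begin{proof}
Attach to each edge of $\TT$ the bracket of the monomials on its two sides. By the Jacobi identity, the three brackets at an inner vertex add up to zero. Summing over the inner vertices gives $\sum_i [u_i, \TT_i] = 0$. This proves existence, as the $\TT_0$ span $\Lie_0$. For uniqueness, attach to a word $u_i v$ the coefficient of $v$ in $M_i$. The equation says that this function is invariant under rotation of words, so it is determined by $M_0$.
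\end{proof}

\section{Reciprocity and equidistribution}
Let $k \geq 2$ and let $P_0, \dots, P_k$ be disjoint finite sets of odd primes. For $\bp = (p_0, \dots, p_k)$ in their product, put
\[
m_i(\bp) = m((p_j)_{j \neq i}; y_{p_i}) \in \Lie_i.
\]
Let $\nu(\bp)$ be the list of the lower invariants
\[
\mu(p_{j_1}, \dots, p_{j_a}; y_{p_i}) \quad (1 \leq a < k), \qquad \mu(p_{j_1}, \dots, p_{j_a}; y_\infty) \quad (1 \leq a \leq k),
\]
where the indices in each invariant are distinct. Every entry of $\nu(\bp)$ is independent of at least one coordinate of $\bp$.

\subsection{The reciprocity law}
A \emph{cube} is a choice of distinct $p_i^0, p_i^1 \in P_i$ for each $i$. Its vertices are the points $\bp^\omega = (p_i^{\omega_i})_i$ with $\omega \in \{0, 1\}^{k + 1}$. We call a cube \emph{flat} if $\nu$ is constant on its vertices.

\begin{theorem}
\label{tRec}
For a flat cube, the elements $M_i = \sum_\omega m_i(\bp^\omega)$ satisfy $\sum_{i = 0}^k [u_i, M_i] = 0$.
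\end{theorem}

\begin{proof}
Let $A$ be the quotient of $\FF_2\langle u_0, \dots, u_k \rangle$ by the monomials with a repeated letter. Define $\psi: F \rightarrow A^\ast$ by sending both $\sigma_{p_i^0}$ and $\sigma_{p_i^1}$ to $1 + u_i$, and all other generators to $1$. The coefficient of $u_{j_1} \cdots u_{j_a}$ in $\psi(y)$ is the sum of the $2^a$ invariants $\mu(p_{j_1}^{\omega_1}, \dots, p_{j_a}^{\omega_a}; y)$. By flatness, $\psi(y_\infty) - 1$ is therefore homogeneous of degree $k + 1$, so that $\psi(y_\infty)^2 = 1$. Likewise, flatness and Lemma \ref{lSplit} give for $p \in \{p_i^0, p_i^1\}$
\begin{equation}
\label{eLongitude}
\psi(y_p) \equiv 1 + M_i(p) \bmod (u_i), \qquad M_i(p) := \sum_{\omega \, : \, p_i^{\omega_i} = p} m_i(\bp^\omega).
\end{equation}
The ideal $(u_i)$ annihilates $u_i$ on both sides, and $(1 + u_i)^2 = 1$. Hence
\begin{equation}
\label{eRelator}
\psi(r_p) = 1 + [u_i, M_i(p)].
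\end{equation}
For all other odd $q$ we have $\psi(r_q) = 1$. Now apply Lemma \ref{lKoch}$(b)$, with $Z$ the group of elements $1 + M$ for $M$ homogeneous of degree $k + 1$.
\end{proof}

\subsection{Equidistribution}
A \emph{cylinder function} on a product of $k + 1$ finite sets is a product of functions with values in $[-1, 1]$, each independent of at least one coordinate. If $b$ is a cylinder function and $f$ is real-valued, then $k + 1$ applications of the Cauchy--Schwarz inequality give the box norm inequality (see \cite{Gowers})
\begin{equation}
\label{eBox}
\left|\EE_{\bp} \, b(\bp) f(\bp)\right|^{2^{k + 1}} \leq \EE_{\bp^0, \bp^1} \prod_{\omega \in \{0, 1\}^{k + 1}} f(\bp^\omega).
\end{equation}

\begin{theorem}
\label{tEqui}
Let $P_i$ be the set of primes in $(z_i, (1 + 1/\log X) z_i]$. Assume that these intervals are disjoint and that
\[
(\log X)^{1/8} \leq \log z_i \leq (\log X)^{1/4} \text{ for } i \in [k], \qquad (\log X)^{3/4} \leq \log z_0 \leq \log X.
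\]
Let $\lambda_i: \Lie_i \rightarrow \FF_2$ be linear forms with $\sum_{i = 0}^k \lambda_i(\TT_i) = 1$ for some tree $\TT$. Then we have for every cylinder function $b$
\[
\EE_{\bp} \, b(\bp) (-1)^{\sum_i \lambda_i(m_i(\bp))} \ll_k \exp(-(\log X)^{1/9}).
\]
\end{theorem}

\begin{proof}
Put $\epsilon = \exp(-\frac{1}{2}(\log X)^{1/8})$. The prime number theorem gives $|P_i| \gg z_i/(\log X)^2 \gg 1/\epsilon$. It suffices to prove a bound $O_k(\epsilon^c)$ with $c = c(k) > 0$. Since $\nu$ takes $O_k(1)$ values, we may restrict to a level set $\nu = \nu_0$. We apply equation (\ref{eBox}) to
\[
f(\bp) = \mathbf{1}_{\nu(\bp) = \nu_0} \cdot (-1)^{\sum_i \lambda_i(m_i(\bp))}.
\]
The terms with $p_i^0 = p_i^1$ for some $i$ contribute $O_k(\epsilon)$. Every other non-zero term comes from a flat cube. By Theorem \ref{tRec} and Lemma \ref{lTree} it equals $(-1)^{\lambda(M_0)}$, for a fixed linear form $\lambda$ on $\Lie_0$ with $\lambda(\TT_0) = 1$.

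Write $c_i = (p_i^0, p_i^1)$ and $\bc = (c_1, \dots, c_k)$. Let $\psi_\bc: F \rightarrow (A/(u_0))^\ast$ send $\sigma_{p_i^0}$ and $\sigma_{p_i^1}$ to $1 + u_i$ for $i \in [k]$, and kill the other generators. For $\ell \in P_0$ we put $h_\bc(\ell) = (-1)^{\lambda(M)}$ if $\psi_\bc$ factors through $\GG$ and $\psi_\bc(y_\ell) = 1 + M$ with $M \in \Lie_0$. Otherwise we put $h_\bc(\ell) = 0$. Since $1 + \Lie_0$ is central, $h_\bc$ is a class function of the Frobenius at $\ell$.

For a flat cube, equation (\ref{eRelator}) and Lemma \ref{lKoch}$(a)$ show that $\psi_\bc$ factors through $\GG$. By equation (\ref{eLongitude}), the right-hand side of equation (\ref{eBox}) is therefore
\[
\EE \, h_\bc(p_0^0) \, h_\bc(p_0^1) \prod_\omega \mathbf{1}_{\nu(\bp^\omega) = \nu_0} + O_k(\epsilon).
\]
Fix $p_0^1$. Then all factors except $h_\bc(p_0^0)$ together form a cylinder function of $(p_0^0, c_1, \dots, c_k)$. After a second application of equation (\ref{eBox}), it remains to show that
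\begin{equation}
\label{eCheb}
\EE_{\ell \in P_0} \prod_{\omega \in \{0, 1\}^k} h_{\bc^\omega}(\ell) \ll_k \epsilon
\end{equation}
whenever $\bc^0$ and $\bc^1$ consist of $4k$ distinct primes.

We may assume that all $\psi_{\bc^\omega}$ factor through $\GG$. Together they cut out a Galois extension $E/\Q$ whose group $H$ is a $2$-group of order $O_k(1)$. Among the finite places only our $4k$ primes ramify, and they do so tamely. Hence $\log |\mathrm{disc}(E)| \ll_k (\log X)^{1/4}$. The product in equation (\ref{eCheb}) is a class function $h$ on $H$.

Choose one prime from each pair $c_i^0$, and let $\gamma \in H$ be the commutator of shape $\TT_0$ in the corresponding inertia generators. Its component at $\omega = 0$ is $1 + \TT_0$, and its other components are trivial. Thus $\gamma$ is a central commutator and $h(\gamma x) = -h(x)$ for all $x \in H$. It follows that $h$ is a linear combination, with coefficients $O_k(1)$, of irreducible characters $\chi$ of degree at least $2$.

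As $H$ is monomial, the Artin $L$-functions of its non-trivial irreducible characters are entire Hecke $L$-functions. The Dedekind zeta function of $E$ contains the factor $L(s, \chi)^{\chi(1)}$, and it has at most one zero, counted with multiplicity, in the classical zero-free region. So $L(s, \chi)$ has no exceptional zero. The prime number theorem for Hecke $L$-functions \cite[Theorems 5.13 and 5.35]{IK} now bounds $\sum_{\ell \in P_0} \chi(\mathrm{Frob}_\ell)$ by $O_k(z_0 \exp(-c \sqrt{\log z_0}))$. This proves equation (\ref{eCheb}).
\end{proof}

\section{Admissible groups}
In this section $M = M_n(\Z_2)$.

\begin{mydef}
An infinite subgroup $\Delta$ of $\GL_n(\Z_2)$ is \emph{admissible} if it is generated by involutions in $\tau(1 + 4M)$, for some diagonal matrix $\tau \neq 1$ with entries $\pm 1$.
\end{mydef}

Fix an admissible group $\Delta$ with Lie algebra $\fg$. The subgroup $\Gamma = \Delta \cap (1 + 4M)$ is torsion-free of index $2$. So the set $\II$ of all involutions of $\Delta$ is contained in $\tau(1 + 4M)$. We fix an element $T \in \II$.

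\subsection{The graded Lie algebra}
Let $L = \bigoplus_{k \geq 1} L_k$ with $L_k = \Delta_k/\Delta_{k + 1}$. It is generated by $L_1$, which is finite and killed by $2$. Hence $L$ is a Lie algebra over $\FF_2$ and every $\Delta_k$ is open. For $k \geq 2$, squaring induces a linear map $\pi: L_k \rightarrow L_{k + 1}$, and $\pi[a, b] = [\pi a, b]$ if $a$ has degree at least $2$.

\begin{lemma}
\label{lLattice}
There are a Lie subring $\Lambda \subseteq M$, which is a $\Z_2$-lattice in $\fg$, and an integer $k_0 \geq 3$ such that $\Delta_k = \exp(2^k \Lambda)$ for all $k \geq k_0$.
\end{lemma}

\begin{proof}
Since $\Delta \subseteq 1 + 2M$, we have $\Delta_k \subseteq 1 + 2^kM$. The sets $\Lambda_k = 2^{-k} \log \Delta_k \subseteq M$ increase with $k \geq 2$, because squares of elements of $\Delta_k$ lie in $\Delta_{k + 1}$. Let $\Lambda$ be the closure of their union. If $a, b \in \Lambda_k$, then as $l \rightarrow \infty$
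\[
2^{-l} \log\left(e^{2^la} e^{2^lb}\right) \rightarrow a + b, \qquad 2^{-2l} \log\left[e^{2^la}, e^{2^lb}\right] \rightarrow [a, b].
\]
So $\Lambda$ is a Lie lattice and $\Delta_k \subseteq \exp(2^k\Lambda)$. By density, some $\Lambda_{k_0}$ contains a basis $(b_i)$ of $\Lambda$. For $k \geq k_0$ the set $\exp(2^k\Lambda)$ is a uniform group generated by the elements $\exp(2^kb_i) \in \Delta_k$, see \cite[Section 9.4]{DDMS}. This gives the reverse inclusion.
\end{proof}

For $k \geq k_0$ we identify $L_k$ with $\fl = \Lambda/2\Lambda$, so that $\pi$ becomes the identity. By applying $\pi$ repeatedly, we give every homogeneous element of degree at least $2$ a \emph{value} in $\fl$. The bracket with $h \in L_1$ induces an endomorphism $E_h$ of $\fl$. For $g \in \II$, the Campbell--Hausdorff formula shows that $(1 - \Ad g)/2$ preserves $\Lambda$ and reduces to $E_g$. This operator is the projection onto the $(-1)$-eigenlattice of $\Ad g$. Consequently $E_g^2 = E_g$, and for $k \geq k_0$
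\begin{equation}
\label{eInverted}
\text{the elements of } \Delta_k \text{ inverted by } g \text{ have image } E_g\fl \text{ in } L_k = \fl.
\end{equation}

Call an element of $L_1$ \emph{even} if it comes from $\Gamma$, and \emph{odd} otherwise. The \emph{weight} of a Lie monomial with letters in $L_1$ is its number of even letters. Let $\fl^j$ be the span of the values of the monomials of length at least $2$ and weight at least $j$. For even $z$, let $a(z)$ be the value of $[T, z]$ modulo $\fl^2$.

\begin{lemma}
\label{lWeight}
After enlarging $k_0$, the following statements hold.
\begin{enumerate}
\item[(a)] We have $\fl^1 = \fl$, and $\fl^j = 0$ for large $j$. Every $E_h$ preserves $\fl^j$, and $E_z\fl^j \subseteq \fl^{j + 1}$ for even $z$.
\item[(b)] For $k \geq k_0$, the space $\fl^j/\fl^{j + 1}$ is spanned by monomials of length $k$ with $j$ even letters and all other letters equal to $T$.
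\item[(c)] If $z$ is even and $a(z) = 0$, then every monomial of weight at least $j$ that has $z$ as a letter has its value in $\fl^{j + 1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every odd letter is $T + z$ with $z$ even. Hence $\fl^j$ is spanned by monomials of weight at least $j$ whose odd letters equal $T$. As $[T, T] = 0$, we get $\fl^1 = \fl$. A monomial of length $k$ and weight $j$ is represented by a commutator in $1 + 2^{k + j}M$. Its value thus comes from $\Lambda \cap 2^jM$, which lies in $2\Lambda$ for large $j$. The rest of $(a)$ is clear.

An involution $g$ inverts $[g, \gamma]$ for every $\gamma \in \Delta$, so $[g, [g, \gamma]] = [g, \gamma]^2$. Therefore $\pi \ad g = (\ad g)^2$ on $L$. Every even $z$ is a sum of elements $z_i = T + g_i$ with $g_i \in \II$. Expanding $(\ad T + \ad g_i)^2$, we find
\begin{equation}
\label{ePi}
\pi \ad T = (\ad T)^2, \qquad \pi \ad z = \ad [T, z] + \sum_i (\ad z_i)^2.
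\end{equation}
When $\pi$ is applied to a monomial, it can be moved onto any bracket in that monomial. Move it onto a bracket of two letters. By equation (\ref{ePi}), $\pi$ maps the span of the monomials of length $k$ and weight at least $j$ into the corresponding span for length $k + 1$. These spans increase inside the finite space $\fl$, so they stabilize at $\fl^j$. This proves $(b)$.

For $(c)$, move $\pi$ onto the bracket that has $z$ as one of its two entries. Equation (\ref{ePi}) produces monomials of weight at least $j + 1$, together with the original monomial with $z$ replaced by $[T, z]$. By assumption and $(b)$, some $\pi^l[T, z]$ is a sum of monomials of weight at least $2$. So the last term also has its value in $\fl^{j + 1}$.
\end{proof}

By part $(a)$, all $E_g$ with $g \in \II$ induce the same idempotent on $\fl^j/\fl^{j + 1}$. Write $V_j$ for its image, and put
\[
m = \sum_{j \geq 1} \dim V_j = \dim E_g\fl.
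\]
This is the dimension of the $(-1)$-eigenspace of $\Ad g$ on $\fg$.

\subsection{Lifting solutions}
\begin{mydef}
Let $k \geq 2$. A \emph{solution of level $k$} for $D$ is the class modulo $\Delta_k$ of a tuple $g \in \II^t$ that generates $\Delta$ and satisfies $c_i(g) \in \Delta_{k + 1}$ for all $i \in [t]$. We write $N_k(D)$ for the number of such classes.
\end{mydef}

Both conditions depend only on $g$ modulo $\Delta_k$. Note also that $N_k(D)$ depends only on the isomorphism class of the topological group $\Delta$.

\begin{lemma}
\label{lLift}
Let $k \geq k_0$ and let $g$ represent a solution of level $k$. Put $E_i = E_{g_i}$ and $U = \bigoplus_{i \in [t]} E_i\fl$. Let $b = b(D, g)$ be the tuple of classes of the $c_i(g)$ in $L_{k + 1} = \fl$, and define
\[
(J\delta)_i = \sum_{l \neq i} R_{il} (E_i\delta_l + E_l\delta_i) \quad \text{for } \delta \in U.
\]
\begin{enumerate}
\item[(a)] We have $b \in U$ and $JU \subseteq U$. The solutions of level $k + 1$ above $g$ correspond bijectively to the $\delta \in U$ with $J\delta = b$.
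\item[(b)] The map $J$ preserves the filtration of $U$ induced by the $\fl^j$, and it acts on the graded piece $V_j^t$ as the matrix $R$.
\item[(c)] For every linear form $\theta$ on $\fl^1/\fl^2$, the vector $(\theta(a(T + g_i)))_{i \in [t]}$ lies in $\ker R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The involutions congruent to $g_i$ modulo $\Delta_k$ are the $g_i' = g_iv_i$ with $v_i \in \Delta_k$ inverted by $g_i$. By equation (\ref{eInverted}), the tuples $g'$ modulo $\Delta_{k + 1}$ are parametrized by $\delta \in U$. Let $\varepsilon_{il}$ be the exponent sum of $g_l$ in $y_i(g)$, and put $w_i = \prod_l v_l^{\varepsilon_{il}}$. Then $y_i(g') \equiv y_i(g)w_i \bmod \Delta_{k + 1}$, and so
\begin{equation}
\label{eLinearize}
c_i(g') \equiv c_i(g) \, [g_i, w_i] \, [v_i, y_i(g)] \bmod \Delta_{k + 2}.
\end{equation}
The last two factors have class $\sum_l \varepsilon_{il}(E_i\delta_l + E_l\delta_i) = (J\delta)_i$, since the term $l = i$ vanishes. Moreover $g_i$ inverts $c_i(g)$ and $g_i'$ inverts $c_i(g')$. Hence $b$ and $b + J\delta$ lie in $U$, which proves $(a)$.

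On $V_j$ all the $E_i$ act as the identity, and $\sum_{l \neq i} R_{il}(\delta_l + \delta_i) = (R\delta)_i$. This is $(b)$. Finally, $c_i(g) \in \Delta_3$ means that $\sum_{l \neq i} R_{il}[g_i, g_l] = 0$ in $L_2$. The value of $[g_i, g_l]$ modulo $\fl^2$ is $a(T + g_i) + a(T + g_l)$, and $(c)$ follows.
\end{proof}

\begin{lemma}
\label{lStart}
There is an integer $k_1 \geq k_0$ such that $N_{k_1}(D)$ is bounded in terms of $\Delta$ and $r = \dim \ker R(D)$ only.
\end{lemma}

\begin{proof}
We claim that for $j \geq 2$, the tuples $g \in \II^t$ with all $c_i(g) \equiv 1 \bmod 2^{j + 1}$ lie in at most $2^{rn^2(j - 2)}$ classes modulo $2^j$. This is clear for $j = 2$. Suppose that $g$ and $g'$ satisfy the congruences modulo $2^{j + 2}$, and that $g_i' = g_i(1 + 2^j\delta_i)$ with $\delta_i \in M$. Write $\tau = 1 + 2e$. The equation $(g_i')^2 = 1$ gives $[e, \delta_i] \equiv \delta_i \bmod 2$. Modulo $2^{j + 2}$, the commutator of $\gamma \in \Delta$ with $1 + 2^j\delta$ is trivial if $\gamma \in \Gamma$, and it is $1 + 2^{j + 1}[e, \delta]$ otherwise. The computation (\ref{eLinearize}), carried out for the filtration $1 + 2^jM$, now gives $R\delta \equiv 0 \bmod 2$. This leaves $2^{rn^2}$ choices for $\delta$ modulo $2$, and the claim follows by induction.

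Choose $k_1 \geq k_0$ with $\Delta \cap (1 + 2^{k_1}M) \subseteq \Delta_{k_0}$. By the claim, the solutions of level $k_1$ lie above at most $2^{rn^2k_1}$ solutions of level $k_0$. By Lemma \ref{lLift}, a solution of level $k \geq k_0$ has at most $|\ker J| \leq 2^{rm}$ lifts to level $k + 1$.
\end{proof}

\subsection{The cokernel}
Our next definition is modelled on the genericity conditions in \cite{Smith0}.

\begin{mydef}
\label{dGeneric}
Let $W_0, \dots, W_\kappa$ be disjoint subsets of $[t]$. We call $R$ \emph{generic} if
\begin{enumerate}
\item[(i)] for each $s \in [\kappa]$, no non-zero vector in $\ker R$ vanishes on $W_s$;
\item[(ii)] the space $\mathcal{E}$ of those $\eta \in \ker R^\top$ that agree on $W_0$ with a vector in $\ker R$ has dimension at most $1$.
\end{enumerate}
\end{mydef}

Keep the notation of Lemma \ref{lLift} and suppose that $k \leq \kappa$. We view the dual of $U$ as the space of tuples $\xi = (\xi_i)$ of linear forms on $\fl$ with $\xi_iE_i = \xi_i$. Let $\Xi = \Xi(R, g)$ be the annihilator of $JU$. As $J$ is an endomorphism, $|\Xi| = |\ker J|$. Hence the number of solutions of level $k + 1$ above $g$ equals
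\begin{equation}
\label{eFourier}
\sum_{\xi \in \Xi} (-1)^{\xi(b)}.
\end{equation}
For $\bi = (i_0, \dots, i_k) \in W_0 \times \dots \times W_k$ and a tree $\TT$, put
\[
\Phi(\xi, \bi, \TT) = \sum_{s = 0}^k \xi_{i_s}(\TT_s(g_\bi)),
\]
where $\TT_s(g_\bi) \in L_k = \fl$ is obtained by substituting $g_{i_l}$ for $u_l$. Let $\Xi_0$ be the subspace of those $\xi \in \Xi$ for which all $\Phi(\xi, \bi, \TT)$ vanish. These are the terms of (\ref{eFourier}) to which Theorem \ref{tEqui} will not apply.

\begin{prop}
\label{pDegenerate}
If $R$ is generic, then $\dim \Xi_0 \leq m$.
\end{prop}

\begin{proof}
Let $j \geq 1$, and let $\xi \in \Xi_0$ be such that all $\xi_i$ vanish on $\fl^{j + 1}$. For $v \in \fl^j$ put $\eta(v) = (\xi_i(v))_{i \in [t]}$. This vector depends only on the projection of $v$ to $V_j$, and it lies in $\ker R^\top$ by Lemma \ref{lLift}$(b)$. We claim that $\eta(v) \in \mathcal{E}$. Granting this, $\Xi_0$ has a filtration whose graded pieces embed in the spaces $\Hom(V_j, \mathcal{E})$, and the proposition follows.

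Suppose that the claim fails. By Lemma \ref{lWeight}$(b)$, it fails for some $v = \TT_0(h_1, \dots, h_k)$, where $j$ of the letters $h_s$ are even and the others equal $T$. Since $\eta(v) \notin \mathcal{E}$, there is a subset $B_0 \subseteq W_0$ with
\[
\sum_{i \in B_0} \xi_i(v) = 1, \qquad \sum_{i \in B_0} w_i = 0 \text{ for all } w \in \ker R.
\]
Put $h_0' = \sum_{i \in B_0} g_i \in L_1$. Taking $w = (1, \dots, 1)$ shows that $h_0'$ is even. Lemma \ref{lLift}$(c)$ then gives $a(h_0') = 0$.

Now let $s \in [k]$. As $g$ generates $\Delta$, we can write $h_s = \sum_{i \in B} g_i$ for some $B \subseteq [t]$. By condition $(i)$ there is $B_s \subseteq W_s$ such that $\sum_{i \in B} w_i = \sum_{i \in B_s} w_i$ for all $w \in \ker R$. Put $h_s' = \sum_{i \in B_s} g_i$. As before, $h_s + h_s'$ is even and $a(h_s + h_s') = 0$. Lemma \ref{lWeight}$(c)$ therefore gives
\[
\TT_0(h') \equiv v \bmod \fl^{j + 1}.
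\]
For $s \in [k]$, the monomial $\TT_s(h')$ contains $h_0'$ and at least $j - 1$ further even letters. So it lies in $\fl^{j + 1}$, again by Lemma \ref{lWeight}$(c)$. By multilinearity
\[
\sum_{\bi \in B_0 \times \dots \times B_k} \Phi(\xi, \bi, \TT) = \sum_{s = 0}^k \sum_{i \in B_s} \xi_i(\TT_s(h')) = \sum_{i \in B_0} \xi_i(v) = 1.
\]
This contradicts $\xi \in \Xi_0$.
\end{proof}

\section{Genericity of the R\'edei matrix}
\label{sGeneric}
Fix $\kappa \geq 2$ and let $X \rightarrow \infty$. Put
\[
\LL = \log \log X, \qquad Y = \exp\left((\log X)^{1/(100\kappa)}\right),
\]
and cut $(Y, \infty)$ into consecutive intervals $(z, (1 + 1/\log X)z]$. To specify a \emph{box}, we fix the even part of $D$ (one of $1, -4, 8, -8$), the odd prime factors of $D$ up to $Y$, and finitely many of the intervals. The box consists of all $D$ obtained by choosing one further prime factor from each of these intervals.

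Within a box, $t$ is constant. Let $S \subseteq [t]$ be the set of positions with $q_i > Y$. For $i \in S$, the prime $q_i$ runs through the set $P_i$ of all primes in an interval with left endpoint $z_i$. We define
\begin{align*}
W_0 &= \left\{i \in S : \log z_i > (\log X)^{3/4}\right\}, \\
W_s &= \left\{i \in S : (\log X)^{\frac{\kappa + s - 1}{8\kappa}} < \log z_i \leq (\log X)^{\frac{\kappa + s}{8\kappa}}\right\} \quad \text{for } s \in [\kappa].
\end{align*}
A box is \emph{typical} if it contains some $D$ with $|D| \leq X$ and
\[
t \leq 2\LL, \qquad t - |S| \leq \frac{\LL}{50\kappa}, \qquad |W_0| \geq \frac{\LL}{5}, \qquad |W_s| \geq \frac{\LL}{10\kappa} \text{ for } s \in [\kappa].
\]
Only $O(X\LL/\log X)$ integers up to $X$ have two prime factors in the same interval. By the Tur\'an--Kubilius inequality, all but $o(X)$ discriminants with $|D| \leq X$ therefore lie in a typical box. Typical boxes are disjoint, and for large $X$ they are contained in the range $|D| \leq 2X$.

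\begin{prop}
\label{pGeneric}
Let $D$ be chosen uniformly from a typical box. Then $R(D)$ is generic with probability $1 - o(1)$, uniformly in the box.
\end{prop}

\begin{proof}
Put $d = t - |S|$, and write $v_S$ for the restriction of a vector $v$ to $S$.

\subsubsection*{Vectors vanishing on $S$}
Suppose that a non-zero vector in $\ker R$ or $\ker R^\top$ vanishes on $S$. Then there is a non-square $e$ with $(e/q_i) = 1$ for all $i \in S$. Namely, $e$ is the product of the $q_j^\ast$, respectively of the $q_j$, over the support of the vector. There are at most $2^{d + 1}$ candidates for $e$, and they satisfy $\log |e| \leq (\log X)^{1/10}$.

For $i \in W_0$, the prime number theorem for Dirichlet characters \cite[Theorem 5.27]{IK} gives the one-sided bound $\sum_{q \in P_i} (e/q) \leq o(|P_i|)$, because an exceptional zero contributes with a negative sign. So the event in question has probability at most $2^{d + 1}(2/3)^{|W_0|} = o(1)$. We exclude it from now on.

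\subsubsection*{Symbols between large primes}
By the \emph{local data} we mean the residues of the $q_i$ modulo $4$, together with the off-diagonal entries $R_{ij}$ for which $i \notin S$ or $j \notin S$. Each of these depends on at most one of the varying primes. We use the estimate \cite[Lemma 2]{FI}
\[
\sum_{a \leq A} \sum_{b \leq B} \alpha_a \beta_b \left(\frac{a}{b}\right) \ll (AB^{5/6} + A^{5/6}B)(\log 3AB)^{7/6},
\]
valid for coefficients bounded by $1$ and supported on odd integers. Consider a non-empty product of symbols $(q_i/q_j)$ with $i < j$ in $S$, multiplied by the indicator function of one value of the local data. Fixing all primes except the two in one symbol, we see that its average over the box is $O(Y^{-1/7})$. There are only $\exp(O(\LL^2))$ possible values of the local data and of the symbols. Up to $o(1)$ in total variation, the $R_{ij}$ with $i < j$ in $S$ are thus independent uniform bits, independent of the local data.

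We work in this model and condition on the local data. With probability $1 - o(1)$, the set $S_3$ of those $i \in S$ with $q_i \equiv 3 \bmod 4$ has at least $|S|/3 \geq \LL/15$ elements, and we assume this. Let $C$ be the symmetric $S \times S$ matrix with row sums zero and $C_{ij} = R_{ij}$ for $i < j$. It is uniformly distributed among all such matrices. By quadratic reciprocity, the vectors $(Rv)_S + Cv_S$ and $(R^\top v)_S + Cv_S$ depend only on $v$ and the local data. Hence, if $v_S$ is not constant, each of the events $Rv = 0$ and $R^\top v = 0$ has probability at most $2^{1 - |S|}$. If $v_S$ and $\eta_S$ are linearly independent modulo constants, then the event $Rv = R^\top\eta = 0$ has probability at most $2^{3 - 2|S|}$.

\subsubsection*{A union bound}
A non-zero $v \in \ker R$ that vanishes on $W_s$ is not constant on $S$. So condition $(i)$ of Definition \ref{dGeneric} fails with probability at most $\sum_s 2^{d + 1 - |W_s|} = o(1)$.

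The vectors in $\ker R^\top$ that are constant on $S$ form a space of dimension at most $1$. For condition $(ii)$ it therefore suffices to exclude pairs $v \in \ker R$, $\eta \in \ker R^\top$ that agree on $W_0$ and have $\eta_S$ non-constant. There are three cases.
\begin{itemize}
\item If $v_S$ is constant, then $\eta$ is constant on $W_0$. Such an $\eta$ exists with probability at most $2^{d + 2 - |W_0|}$.
\item Pairs with $v_S$ and $\eta_S$ independent modulo constants exist with probability at most $2^{2d + 3 - |W_0|}$.
\item In the remaining case $v_S + \eta_S$ is constant, hence zero. For $i \in S_3$, quadratic reciprocity gives
\[
0 = (Rv)_i + (R^\top\eta)_i = v_i + \sum_{j \in S_3} v_j + \sum_{j \notin S} (R_{ij}v_j + R_{ji}\eta_j).
\]
So the restriction of $v$ to $S_3$ is determined by $2d + 1$ bits. This leaves at most $2^{2d + 1 + |S| - |S_3|}$ pairs, and the total probability is at most $2^{2d + 2 - |S_3|}$.
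\end{itemize}
All three bounds are $o(1)$, since $2d \leq \LL/25$.
\end{proof}

\section{Proof of Theorem \ref{tUniform}}
We will reduce our main theorems to the following result about a single group.

\begin{theorem}
\label{tFixed}
Let $\Delta$ be an admissible group with semisimple Lie algebra, and let $r \geq 1$. There is a constant $C$ such that for all $k \geq 2$ the set
\[
\{D : \dim \ker R(D) \leq r \textup{ and } N_k(D) > 0\}
\]
has upper density at most $C2^{-k}$.
\end{theorem}

\subsection{Reduction to a single group}
Smith \cite[Theorem 1.12]{Smith} proved that twice the $2$-part of the ordinary class group has a limiting distribution of total mass one, both for real and for imaginary quadratic fields. The narrow class group is an extension of the ordinary one by a group of order at most $2$. Hence for every $\epsilon > 0$ there is a power $B$ of $2$ such that
\begin{equation}
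\label{eTight}
|2\Cl(K)[2^\infty]| \leq B
\end{equation}
holds outside a set of upper density $\epsilon$. For such $K$, the group $G_K^{\mathrm{ab}}$ is killed by $2B$, and $\dim \ker R(D) \leq r := 1 + \log_2 B$.

\begin{proof}[Proof that Theorem \ref{tRep} implies Theorem \ref{tUniform}]
Let $K$ satisfy equation (\ref{eTight}), and let $U$ be a uniform quotient of $G_K$ of dimension $d > 0$. Since $U/U^4 \cong (\Z/4\Z)^d$, we have $d \leq r$. The Lie lattice $\mathfrak{u}$ of $U$ satisfies $[\mathfrak{u}, \mathfrak{u}] \subseteq 4\mathfrak{u}$, so the adjoint representation $U \rightarrow \GL_d(\Z_2)$ is trivial modulo $4$. It is non-trivial, because otherwise $U \cong \Z_2^d$, whereas $G_K^{\mathrm{ab}}$ is finite. By Theorem \ref{tRep} with $n = r$, such $K$ have density zero. Now let $\epsilon \rightarrow 0$.
\end{proof}

\begin{proof}[Proof that Theorem \ref{tFixed} implies Theorem \ref{tRep}]
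Let $K$ satisfy equation (\ref{eTight}), and let $\rho: G_K \rightarrow 1 + 4M_n(\Z_2)$ be non-trivial. Put $\rho'(\gamma) = \rho(x_1 \gamma x_1)$ and $M = M_{2n}(\Z_2)$. In a suitable basis, the representation of $\widetilde{G}_K$ induced from $\rho$ is given by
\[
\widetilde{\rho}(x_1) = \tau := \begin{pmatrix} 1 & 0 \\ 0 & -1 \end{pmatrix}, \qquad \widetilde{\rho}|_{G_K} = \frac{1}{2}\begin{pmatrix} \rho + \rho' & \rho - \rho' \\ \rho - \rho' & \rho + \rho' \end{pmatrix}.
\]
For $\gamma = x_1x_i$ we have $\rho'(\gamma) = \rho(\gamma)^{-1}$, and therefore $\widetilde{\rho}(\gamma) \in 1 + 4M$. So $\widetilde{\rho}(x_i) \in \tau(1 + 4M)$ for all $i$. By equation (\ref{eTower}), the image $\Delta_\rho$ of $\widetilde{\rho}$ is admissible, and $\Gamma_\rho := \Delta_\rho \cap (1 + 4M)$ equals $\widetilde{\rho}(G_K)$.

Let $j$ be maximal with $\Gamma_\rho \subseteq 1 + 2^jM$. Then $\gamma \mapsto \gamma - 1 \bmod 2^{2j}$ is an additive character of $\Gamma_\rho$ whose image has an element of order $2^j$. Hence $2^j \leq 2B$, and $\Gamma_\rho$ is non-trivial modulo $4B$.

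The closed subgroups of $\langle \tau \rangle(1 + 4M)$ form a compact space, in which two groups are close if they have the same image modulo a high power of $2$. Let $\mathcal{C}$ be the closure of the set of all the groups $\Delta_\rho$ above, and let $\Delta \in \mathcal{C}$. Then $\Gamma = \Delta \cap (1 + 4M)$ is non-trivial, and its finite abelian quotients are killed by $2B$. A limit of involutions in $\tau(1 + 4M)$ is an involution. By compactness, $\Delta$ thus has for each $j$ a neighbourhood with the following property:
\begin{itemize}
\item[$(\ast)$] every $\Delta'$ in it has the same image as $\Delta$ modulo $2^j$, and every involution of $\Delta'$ is congruent modulo $2^j$ to an involution of $\Delta$.
\end{itemize}
In particular $\Delta$ is generated by involutions, so it is admissible.

Let $\fg$ be its Lie algebra. By the Campbell--Hausdorff formula, the logarithm induces a homomorphism $\Gamma \rightarrow \fg/[\fg, \fg]$ with open image. Hence $\fg = [\fg, \fg]$, and the quotient $\fs$ of $\fg$ by its radical is non-zero and semisimple. Let $\overline{\Delta}$ be the image of $\Delta$ in $\Aut(\fs)$. This is a compact open subgroup with Lie algebra $\fs$, and it preserves the image of $\fg \cap M$ in $\fs$. On this lattice the involutions of $\Delta$ act trivially modulo $2$, and their actions all agree modulo $4$. None of them acts trivially, since otherwise they all would. An involution of a $\Z_2$-lattice that is trivial modulo $2$ is diagonalizable. We conclude that $\overline{\Delta}$ is admissible.

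Given $k$, choose $j$ such that $\Delta \cap (1 + 2^jM)$ maps into $\overline{\Delta}_{k + 1}$, and let $\mathcal{U}_k(\Delta)$ be an open neighbourhood satisfying $(\ast)$. Suppose that $\Delta_\rho \in \mathcal{U}_k(\Delta)$. Replace each $\widetilde{\rho}(x_i)$ by an involution of $\Delta$ congruent to it modulo $2^j$, and map the result to $\overline{\Delta}$. By equation (\ref{eTower}), this gives a solution of level $k$ for $D$ in $\overline{\Delta}$.

There are finitely many semisimple Lie algebras over $\Q_2$ of each dimension, and each $\Aut(\fs)$ has countably many compact open subgroups. So the groups $\overline{\Delta}$ fall into countably many isomorphism classes $\Delta^{(1)}, \Delta^{(2)}, \dots$. For each $l$, choose $k(l)$ such that the set in Theorem \ref{tFixed}, for the group $\Delta^{(l)}$ and the level $k(l)$, has upper density at most $\epsilon 2^{-l}$. To $\Delta \in \mathcal{C}$ with $\overline{\Delta} \cong \Delta^{(l)}$ we attach the neighbourhood $\mathcal{U}_{k(l)}(\Delta)$. Finitely many of these cover $\mathcal{C}$. Hence our fields $K$ lie in a finite union of the chosen sets, which has upper density at most $\epsilon$. Together with the exceptions to equation (\ref{eTight}), we get upper density at most $2\epsilon$.
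\end{proof}

\subsection{A first moment computation}
\begin{proof}[Proof of Theorem \ref{tFixed}]
Let $k_1$ be as in Lemma \ref{lStart}. It suffices to prove the bound at a level $\kappa \geq k_1$, with a constant independent of $\kappa$. We use the boxes of Section \ref{sGeneric} for this $\kappa$. Fix a typical box, and write $\EE$ for the average over it. Let $\mathcal{R}$ be the set of generic $t \times t$ matrices with kernel of dimension at most $r$, and let $\mathbf{1}_\mathcal{R}$ be the indicator function of the event $R(D) \in \mathcal{R}$. We claim that
\begin{equation}
\label{eStep}
\EE[\mathbf{1}_\mathcal{R} N_{k + 1}] \leq 2^m \, \EE[\mathbf{1}_\mathcal{R} N_k] + o(1) \quad \text{for } k_1 \leq k < \kappa,
\end{equation}
uniformly in the box.

\subsubsection*{Proof of the claim}
Choose a representative $g$ for each class of $\II^t$ modulo $\Delta_k$. Let $\mathbf{1}_{R, g}(D)$ indicate that $R(D) = R$ and that $g$ is a solution of level $k$ for $D$. By equation (\ref{eFourier}) we have
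\[
\mathbf{1}_\mathcal{R}(D) N_{k + 1}(D) = \sum_{R, g} \, \sum_{\xi \in \Xi(R, g)} \mathbf{1}_{R, g}(D) (-1)^{\xi(b(D, g))},
\]
where the first sum runs over the pairs with $R \in \mathcal{R}$ and $\mathbf{1}_{R, g}$ not identically zero. By Proposition \ref{pDegenerate}, the terms with $\xi \in \Xi_0$ contribute at most $2^m \mathbf{1}_\mathcal{R}(D) N_k(D)$. There are $\exp(O(\LL^2))$ triples $(R, g, \xi)$. So it is enough to show that
\begin{equation}
\label{eOscillate}
\EE\left[\mathbf{1}_{R, g}(D) (-1)^{\xi(b(D, g))}\right] \ll \exp(O(\LL) - (\log X)^{1/9}) \quad \text{for } \xi \notin \Xi_0.
\end{equation}

Choose $\bi$ and $\TT$ with $\Phi(\xi, \bi, \TT) = 1$. Fix all prime factors of $D$ except $p_s = q_{i_s}$ for $0 \leq s \leq k$, and write $\bp = (p_0, \dots, p_k)$. For each $i \in [t]$, apply Lemma \ref{lSplit} to $y_{q_i}$ and the tuple of those $p_s$ that differ from $q_i$. After applying $\ev_{D, g}$ we obtain
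\[
y_i(g) = \beta_i w_i.
\]
If $i$ is not one of the $i_s$, then the tuple has $k + 1$ entries and $\beta_i \in \Delta_{k + 1}$. If $i = i_s$, then $\beta_i \in \Delta_k$, and its class in $L_k$ is $m_s(\bp)$ evaluated at $g_\bi$.

The element $w_i$ is a fixed word in the elements $\ev_{D, g}(e_I(y_{q_i}))$ with $I \neq \varnothing$. Each of these is independent of the primes indexed by $I$. We partition the set of $\bp$ with $R(D) = R$ according to the classes of all these elements modulo $\Delta_{k + 1}$. There are $\exp(O(\LL))$ parts. The indicator function of each part is a cylinder function, because an off-diagonal entry of $R(D)$ depends on at most two of the $k + 1 \geq 3$ primes. We have
\[
c_i(g) \equiv [g_i, w_i] \, [g_i, \beta_i] \bmod \Delta_{k + 2}.
\]
On each part the first factor is constant modulo $\Delta_{k + 2}$, and the second lies in $\Delta_{k + 1}$. Hence $\mathbf{1}_{R, g}$ is constant on each part. On the parts where it equals $1$, the relation $\xi_iE_i = \xi_i$ gives
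\[
\xi(b(D, g)) = \text{constant} + \sum_{s = 0}^k \lambda_s(m_s(\bp)),
\]
where $\lambda_s$ evaluates an element of $\Lie_s$ at $g_\bi$ and then applies $\xi_{i_s}$. Since $\sum_s \lambda_s(\TT_s) = \Phi(\xi, \bi, \TT) = 1$, Theorem \ref{tEqui} applies to each part. This proves equation (\ref{eOscillate}), and with it the claim.

\subsubsection*{End of proof}
From Lemma \ref{lStart} and equation (\ref{eStep}) we get
\[
\EE[\mathbf{1}_\mathcal{R} N_\kappa] \leq C_1 2^{m\kappa} + o(1),
\]
where $C_1$ depends only on $\Delta$ and $r$.

The group $\Delta_{k_0}$ permutes the solutions of level $\kappa$ by conjugation. Suppose that $\exp(v)$, with $v \in 2^{k_0}\Lambda$, fixes one of them. Since a solution generates $\Delta$, the element $\exp(v)$ is central modulo $\Delta_\kappa$. Cosets of $\Delta_\kappa$ correspond to additive cosets of $2^\kappa\Lambda$ by \cite[Corollary 4.15]{DDMS}, so $v$ is $\Delta$-invariant modulo $2^\kappa\Lambda$. As $\fg$ is semisimple, it has no non-zero $\Delta$-invariants. Hence $v \in 2^{\kappa - c}\Lambda$ for a constant $c$ depending only on $\Delta$. It follows that
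\[
N_\kappa(D) > 0 \quad \Longrightarrow \quad N_\kappa(D) \geq 2^{(\kappa - c - k_0)\dim \fg}.
\]
Finally $m < \dim \fg$, because $-1$ is not an automorphism of the non-abelian Lie algebra $\fg$. By Markov's inequality and Proposition \ref{pGeneric}, the proportion of $D$ in the box with $\dim \ker R(D) \leq r$ and $N_\kappa(D) > 0$ is at most $C_2 2^{-\kappa} + o(1)$, with $C_2$ depending only on $\Delta$ and $r$. The typical boxes have total size at most $4X$ and contain all but $o(X)$ of the discriminants with $|D| \leq X$. Summing over them proves the theorem.
\end{proof}

\end{document}
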